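\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\seg}{\mathrm{seg}}

\title{Sharp Kakeya and Nikodym maximal estimates\\ beyond Bourgain's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain $L^p$ bounds, sharp up to $\delta^{-\epsilon}$, for two classes of maximal operators that violate the Euclidean Kakeya bounds. The first class consists of curved Kakeya operators of polynomial phases. For quadratic phases we reach the exponent $\lfloor(2n+1)/3\rfloor$, which is optimal when $n\equiv1\pmod 6$. The second consists of Nikodym operators on Riemannian quotients of space forms, among them the complex and quaternionic space forms. In both classes the only exponents left out lie strictly between two consecutive integers.

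One consequence is an optimal dichotomy in every dimension $n\ge3$. The Nikodym maximal operator of a Riemannian manifold has $L^n$ norm $O(\delta^{-\epsilon})$ if the curvature is constant. Otherwise the norm is at least $c\,\delta^{-1/(3n)}$, and the exponent $1/(3n)$ is attained.

The proofs rest on a general reduction. Using the Euclidean Kakeya maximal theorem in lower dimensions, we show that it suffices to consider sets that nearly contain whole straight pieces of the curves.
\end{abstract}

\tableofcontents

\section{Introduction}

This introduction recalls three problems and what is known about them, and ends with a list of notation. The new results are in Section \ref{sec:main}. Throughout, $n\ge3$ and $m:=n-1$.

\subsection{Curved Kakeya problem}

Consider a smooth translation-invariant phase function
\begin{equation}\label{eq:phase}
\phi(x,t;y)=x\cdot y+\psi(t;y),\qquad \psi(0;y)=0,\qquad \det\partial_t\nabla_y^2\psi(0;0)\neq0,
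\end{equation}
where $x,y\in\R^m$ and $t\in\R$. The last requirement is H\"ormander's non-degeneracy condition. The phase is \emph{positive definite} if the matrix in it is. Fix a small $\epsilon_\phi>0$. For $|y|\le\epsilon_\phi$, the curved Kakeya maximal function is
\begin{equation}
\cK_\delta f(y):=\sup_{\omega\in\R^m}\delta^{-m}\int_{|t|\le\epsilon_\phi}\int_{|x+\nabla_y\psi(t;y)-\omega|<\delta}|f(x,t)|\,dx\,dt .
\end{equation}
Write $\|\cK_\delta\|_p$ for its $L^p\to L^p$ norm. Testing on a $\delta$-ball gives $\|\cK_\delta\|_p\gtrsim\delta^{1-n/p}$. The \emph{critical exponent} of $\phi$ is the supremum of those $p\le n$ for which
\begin{equation}\label{eq:conj}
\|\cK_\delta\|_p\lesssim_\epsilon\delta^{1-\frac np-\epsilon}\qquad\text{for all }\epsilon>0.
\end{equation}

For straight lines the critical exponent is $n$. This is the Kakeya maximal conjecture, which was settled in a recent manuscript.

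\begin{theorem}[OpenAI {\cite[Corollary 9.1]{OAI26}}]\label{thm:OAI}
Let $N\ge2$. For $e\in S^{N-1}$, let $f^*_\delta(e)$ be the supremum of the averages of $|f|$ over tubes of length $1$ and radius $\delta$ parallel to $e$. Then
\[
\|f_\delta^*\|_{L^N(S^{N-1})}\lesssim_N(\log(2/\delta))^{2(N-1)/N}\|f\|_{L^N(\R^N)}.
\]
\end{theorem}

Tao \cite{Tao99} proved that the Kakeya and Nikodym maximal conjectures are equivalent; see also \cite[Chapter 22]{Mat15}. Hence the supremum of the averages over all such tubes containing a given point is bounded on $L^N(\R^N)$, with norm $O_\epsilon(\delta^{-\epsilon})$.

The worst possible behavior is also known.

\begin{theorem}[Wisewell \cite{Wis05}, Bourgain \cite{Bou91}]
The critical exponent is always at least $\frac{n+1}2$. If $n$ is odd, it equals $\frac{n+1}{2}$ for some phases.
\end{theorem}

Bourgain and Guth \cite{BG11} improved on this in even dimensions. The Euclidean behavior requires Bourgain's condition \cite{Bou91,GWZ24}. Under that condition He and Jian \cite{HJ26} showed that curved Kakeya sets have full dimension.

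Much less is known between the two extremes. Gains over $\frac{n+1}2$ for maximal functions or for Kakeya sets were found by Chen, Gan, Guo, Hickman, Iliopoulou and Wright \cite{CGGHIW25}, by Nadjimzadah \cite{Nad25}, and by Guo, Liu and Xi \cite{GLX25}. These gains are not matched by examples.

The work closest to ours is that of Nadjimzadah \cite{Nad26}, who lifted polynomial curves to lines in a space of higher dimension. Together with Theorem \ref{thm:OAI}, lifting gives $\|\cK_\delta\|_p\lesssim\delta^{-\epsilon}$ for some $p>n$. Interpolating with such a bound, however, does not yield \eqref{eq:conj} for any $p>\frac{n+1}2$.

\subsection{Nikodym problems on manifolds}

Let $\cM$ be a smooth Riemannian manifold of dimension $n$. Let $U\subset\cM$ be a geodesic ball of sufficiently small radius $\epsilon_\cM$. For $x\in U$, put
\begin{equation}
\cN_\delta f(x):=\sup_\gamma\delta^{-m}\int_{\gamma^\delta}|f|.
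\end{equation}
Here $\gamma:[-\epsilon_\cM,\epsilon_\cM]\to\cM$ runs over the unit speed geodesics with $\gamma(0)=x$, and $\gamma^\delta$ is the $\delta$-neighborhood of $\gamma$. We define $\|\cN_\delta\|_p$ and the critical exponent as before.

Minicozzi and Sogge \cite{MS97} discovered that the Euclidean bounds can fail. For constant curvature, Sogge \cite{Sog99} and Xi \cite{Xi17} reached the exponent $\frac{n+2}2$. Gao, Liu and Xi \cite{GaoLX25} reduced this case to the Euclidean one, so its critical exponent is now known to be $n$.

Dai, Gong, Guo and Zhang \cite{DGGZ24} proved that an analytic metric satisfies Bourgain's condition exactly when its curvature is constant. They also began a systematic study of intermediate examples in dimension three, building on Sogge's chaotic curvature condition; see also \cite{DGG26}. Their theorem raises two questions. How close to the Euclidean bounds can a metric of non-constant curvature come? What are the correct bounds on the simplest such manifolds, for instance on complex projective space?

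\subsection{H\"ormander-type oscillatory integrals}

For a smooth amplitude $a$ supported near the origin, let
\[
T_Nf(x,t):=\int e^{iN\phi(x,t;y)}a(x,t;y)f(y)\,dy .
\]
One asks for which $q$ we have
\begin{equation}\label{eq:osc}
\|T_Nf\|_{L^q(\R^n)}\lesssim_\epsilon N^{-\frac nq+\epsilon}\|f\|_{L^q(\R^m)}.
\end{equation}
Let $n$ be odd and $\phi$ positive definite. Guth, Hickman and Iliopoulou \cite{GHI19} proved \eqref{eq:osc} for $q\ge2+\frac8{3m}$, and this range is optimal over all such phases. Better Kakeya estimates give a better range. The following is the main theorem of \cite{BHR26} with $\sigma=n-1$ and $\beta=\frac{m-k}{k+1}$.

\begin{theorem}[Ballesta-Yag\"ue, Hickman and Roy \cite{BHR26}]\label{thm:BHR}
Let $n$ be odd, $\phi$ positive definite, $\frac m2\le k\le m$ and $s=1+\frac1k$. For $1\le R\le N$, consider tubes of radius $R^{1/2}$ around the curves of $N\phi(\cdot/N;y)$, over a common time interval of length $4R$. Suppose that, uniformly in $N$ and in the interval, every family $\mathbb T$ of such tubes with $R^{-1/2}$-separated directions $y$ satisfies
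\begin{equation}\label{eq:BHR}
\Big\|\sum_{T\in\mathbb T}\mathbf 1_T\Big\|_{s}\lesssim_\epsilon R^{\frac{m-k}{2(k+1)}+\epsilon}\Big(\sum_{T\in\mathbb T}|T|\Big)^{1/s}.
\end{equation}
Then \eqref{eq:osc} holds for $q\ge 2+\frac{4(2k+m)}{m(4k+m)}$.
\end{theorem}

\medskip
\noindent\textbf{Notations.}
\begin{enumerate}
\item $|E|$ is the outer Lebesgue measure of $E$, and $B(x,r)$ is a ball.
\item Implicit constants may depend on the dimension, on $p$, and on the phase, metric or curve system under discussion. They never depend on the scales, the sets or the density parameters $\lambda,\mu$.
\item $A\lessapprox B$ means that $A\lesssim_\epsilon\delta^{-\epsilon}B$ for every $\epsilon>0$.
\item For $u\in\R$ we write $G(u):=(\lfloor u\rfloor,\lceil u\rceil)$. This open interval is empty when $u$ is an integer.
\item The curvature tensor is normalized so that Jacobi fields solve $J''+R(J,\gamma')\gamma'=0$.
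\end{enumerate}

\section{Statement of main results}\label{sec:main}

We start with polynomial phases.

\begin{definition}\label{def:degree}
A phase \eqref{eq:phase} has \emph{degree $D$} if there are positive integers $d_1,\dots,d_m$ with sum $D$ such that the following hold.
\begin{enumerate}
\item[(1)] Each $\partial_{y_i}\psi(t;y)$ is a polynomial in $t$ of degree at most $d_i$.
\item[(2)] If $c_i(y)$ is its coefficient of $t^{d_i}$, then $y\mapsto(c_1(y),\dots,c_m(y))$ has non-zero Jacobian at $y=0$.
\end{enumerate}
\end{definition}

For example, $\psi=\sum_{j=1}^dt^j\psi_j(y)$ has degree $md$ if the Hessians of $\psi_1$ and $\psi_d$ are non-degenerate. Straight lines have degree $m$. Put
\[
p_D:=1+\frac{mD}{2D-m},\qquad
\alpha_D(p):=\frac1p\max\Big\{n-p,\ \frac{m(D+1-p)}{2D},\ 0\Big\}.
\]
The first entry of the maximum is the largest exactly when $p\le p_D$.

\begin{theorem}\label{thm:phase}
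\begin{enumerate}
\item[(a)] If $\phi$ has degree $D$, then
\[
\|\cK_\delta\|_p\lessapprox\delta^{-\alpha_D(p)}\qquad\text{for all }p\in[1,\infty)\setminus G(p_D).
\]
In particular, \eqref{eq:conj} holds for $1\le p\le\lfloor p_D\rfloor$.
\item[(b)] Let $n$ be odd and $D=\ell m/2$, where $\ell\ge2$ is an integer. There is a positive definite phase of degree $D$ with $\|\cK_\delta\|_p\gtrsim\delta^{-\alpha_D(p)}$ for all $p\ge1$.
\end{enumerate}
\end{theorem}

As $D$ increases from $m$ to $\infty$, the number $p_D$ decreases from $n$ to $\frac{n+1}2$. Thus Theorem \ref{thm:phase} connects the two known extremes. If $\ell-1$ divides $m/2$, then $p_D$ is an integer and the theorem is sharp for every $p$.

For quadratic phases we have $D=2m$ and $p_D=\frac{2n+1}3$. The proof of (a) uses only the curves. It therefore covers all of Wisewell's parabolas $x=\omega-ty-t^2Cy$ with $C$ invertible, symmetric or not.

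\begin{corollary}\label{cor:osc}
Let $n$ be odd, let $\phi$ be positive definite of degree $D$, and put $k=\lfloor p_D\rfloor-1$. Then \eqref{eq:osc} holds for
\[
q\ge2+\frac{4(2k+m)}{m(4k+m)}.
\]
For $D=2m$ and $n\equiv1\pmod6$, this is the range $q\ge2+\frac{28}{11m}$.
\end{corollary}

We turn to manifolds. Say that $\cM$ is an \emph{$r$-quotient} if it is locally the base of a Riemannian submersion with $r$-dimensional fibers whose total space has constant curvature. The total space may be semi-Riemannian.

The Hopf fibrations of spheres and of anti-de Sitter spaces show that complex projective and hyperbolic spaces are $1$-quotients. Their quaternionic analogues are $3$-quotients. The quotient of $\R^3$ by a group of screw motions is the surface
\[
Z=\Big(\R^2,\ d\varrho^2+\frac{\varrho^2}{1+\varrho^2}\,d\theta^2\Big),
\]
whose curvature is $3(1+\varrho^2)^{-2}$. So $Z^r\times\R^{n-2r}$ is an $r$-quotient. Put
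\[
\beta_r(p):=\frac1p\max\Big\{n-p,\ \frac{n+r-p}3,\ 0\Big\}.
\]

\begin{theorem}\label{thm:mfd}
\begin{enumerate}
\item[(a)] If $\cM$ is an $r$-quotient, then
\[
\|\cN_\delta\|_p\lessapprox\delta^{-\beta_r(p)}\qquad\text{for all }p\in[1,\infty)\setminus G(n-\tfrac r2).
\]
\item[(b)] If $\cM$ is any smooth manifold whose sectional curvature is not constant on $U$, then $\|\cN_\delta\|_p\gtrsim\delta^{-\beta_1(p)}$ for all $p\ge1$.
\item[(c)] We have $\|\cN_\delta\|_p\gtrsim\delta^{-\beta_r(p)}$ for all $p\ge1$ in the following cases: $r=3$ and $\cM$ is a quaternionic projective or hyperbolic space with $n\ge16$; or $3r\le n$ and $\cM=Z^r\times\R^{n-2r}$.
\end{enumerate}
\end{theorem}

On complex projective and hyperbolic spaces, this determines $\|\cN_\delta\|_p$ up to $\delta^{-\epsilon}$ for every $p\notin(n-1,n)$. For even $r\le n/3$, the critical exponent of $Z^r\times\R^{n-2r}$ is exactly $n-\frac r2$. Taking $p=n$ gives a sharp quantitative counterpart of the theorem of \cite{DGGZ24}, with no analyticity assumption.

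\begin{corollary}\label{cor:gap}
If the curvature of $\cM$ is constant, then $\|\cN_\delta\|_n\lessapprox1$. If it is not constant on $U$, then $\|\cN_\delta\|_n\gtrsim\delta^{-\frac1{3n}}$. The exponent $\frac1{3n}$ is optimal for every $n\ge3$. It is attained by $Z\times\R^{n-2}$ and, for even $n$, by the complex projective and hyperbolic spaces.
\end{corollary}

Both upper bounds come from one principle, which needs no algebraic structure.

\begin{definition}\label{def:system}
A \emph{curve system} consists of a bounded set $X\subset\R^n$, a compact interval $J$, a bounded set $Y$ in some Euclidean space, and for each $y\in Y$ a family $\Gamma(y)$ of $C_0$-bi-Lipschitz curves $\gamma:J\to X$.

Let $\kappa>1$. The system is \emph{$\kappa$-straight} if for each $x\in X$ there is a $C_0$-bi-Lipschitz map $\Psi_x:X\to\R^n$ with the following property. Whenever $\gamma$ belongs to the system, $I\subset J$ is an interval of length $\tau$, and $\gamma(I)$ meets $B(x,\tau)$, there is an affine map $l:I\to\R^n$ with
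\[
C_0^{-1}\le|l'|\le C_0,\qquad|\Psi_x\circ\gamma-l|\le C_0\tau^\kappa\ \text{ on }I.
\]
\end{definition}

Given $0<\delta\le\frac12$, divide $J$ into $\lceil\delta^{-1/\kappa}\rceil$ intervals $I$ of equal length $\tau\simeq\delta^{1/\kappa}$. Call $I$ \emph{full} for $(\gamma,E)$ if $|\gamma^{-1}(E)\cap I|\ge\tau(\log\frac1\delta)^{-2}$. Define
\begin{align*}
Y(E,\lambda)&:=\{y:\ |\gamma^{-1}(E)|\ge\lambda\text{ for some }\gamma\in\Gamma(y)\},\\
Y^\seg_\delta(E,\lambda)&:=\{y:\ \text{some }\gamma\in\Gamma(y)\text{ has at least }\lambda/\tau\text{ full intervals}\}.
\end{align*}
Let $\bK(p,A)$ be the statement that
\begin{equation}\label{eq:K}
|Y(E,\lambda)|\lessapprox\delta^{-A}\lambda^{-p}K\delta^n
\end{equation}
for all $\lambda>0$ and all unions $E$ of $K$ balls of radius $\delta$. Let $\bK^\seg(p,A)$ be the same statement with $Y^\seg_\delta$ in place of $Y$.

\begin{theorem}\label{thm:red}
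Let $p\in\{1,\dots,n\}$ and $A\ge n-p$. For every $\kappa$-straight curve system, $\bK^\seg(p,A)$ implies $\bK(p,A)$.
\end{theorem}

Here is the idea. Arcs of length $\tau$ are straight at scale $\delta$. If such arcs meet $E$ in a proportion $\mu$ of their length, we would like to add them to $E$. Theorem \ref{thm:OAI} in $\R^n$ allows this at a cost $\mu^{-n}$ in volume, but we can afford only $\mu^{-p}$. We therefore measure the enlarged set by its $p$-dimensional Hausdorff content. A generic projection to $\R^p$ shows that the cost is then $\mu^{-p}$. An efficient cover of the enlarged set may use balls much larger than $\delta$, and these are handled by induction on scales.

Let us state the limits of these results. All the upper bounds depend on Theorem \ref{thm:OAI}. The integrality of $p$ is used only in Proposition \ref{prop:content}, and we do not know whether that proposition holds for real $p$. Inside the intervals $G(\cdot)$, interpolation leaves a factor of at most $\delta^{-1/(4p)}$ between our upper and lower bounds. In particular, we locate the critical exponent of complex projective space only within $[n-1,n-\frac12]$. We do not determine the critical exponent of a generic smooth phase, and Corollary \ref{cor:osc} is not claimed to be sharp.

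\section{Proof of Theorem \ref{thm:red}}

\subsection{Preliminaries on straight lines}

We use Theorem \ref{thm:OAI} in the following form.

\begin{lemma}\label{lem:eucl}
Fix $C\ge1$. Let $F\subset\R^N$ be a union of $K$ balls of radius $\rho\lesssim1$, and let $\lambda>0$. Each of the following sets has measure $\lesssim_{\epsilon,N,C}\rho^{-\epsilon}\lambda^{-N}K\rho^N$.
\begin{enumerate}
\item[(i)] For $N\ge1$: the set of $x\in B(0,C)$ lying on a line that meets $F\cap B(0,C)$ in length at least $\lambda$.
\item[(ii)] For $N\ge2$: the set of $v\in\R^{N-1}$ with $|v|\le C$ such that, for some $u\in\R^{N-1}$, we have $|\{t\in[-1,1]:(u+tv,t)\in F\}|\ge\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N=1$, the set in (i) is empty unless $2K\rho\ge\lambda$. Let $N\ge2$. After a fixed dilation, the segments in question have length at most $1$. Let $F'$ be the union of the doubled balls. The average of $\mathbf 1_{F'}$ over a unit $\rho$-tube around such a segment is $\gtrsim\lambda$. Now apply Chebyshev's inequality to Theorem \ref{thm:OAI} for (ii), and to its Nikodym form for (i).
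\end{proof}

\subsection{A Nikodym estimate for Hausdorff content}

The next proposition combines Lemma \ref{lem:eucl} with Kaufman's proof of the Marstrand projection theorem, for which see \cite{Mat15}. A \emph{chord} is the intersection of a line with $B(0,1)$.

\begin{proposition}\label{prop:content}
Let $p\in\{1,\dots,n\}$, and let $F\subset\R^n$ be a union of $K$ balls of radius $\rho\le\frac12$. Let $F^*$ be the union of all chords that meet $F$ in length at least $\mu$. Then $F^*$ can be covered by balls of radii $r_i$, with $\rho\le r_i\lesssim1$, such that
\[
\sum_ir_i^p\lesssim_\epsilon\rho^{-\epsilon}\mu^{-p}K\rho^p.
\]
\end{proposition}

\begin{proof}
We may take $\rho$ to be dyadic. For a dyadic cube $Q$ of side $\rho$, put $h(Q)=\rho^p$ if $Q$ meets $F^*$, and $h(Q)=0$ otherwise. For larger dyadic cubes, of side $\ell(Q)\le1$, define recursively
\[
h(Q)=\min\Big\{\ell(Q)^p,\sum_{Q'\text{ child of }Q}h(Q')\Big\}.
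\]
Let $h$ be the sum of $h(Q)$ over the unit cubes. By construction, $F^*$ has a cover by dyadic cubes with sides in $[\rho,1]$ and $\sum\ell(Q)^p=h$. It remains to bound $h$.

Give each unit cube $Q$ the mass $h(Q)$. Pass mass down from each cube to its children $Q'$ in proportion to $h(Q')$. Finally, put the mass of each $\rho$-cube at a point of $F^*$ in that cube. This yields a finitely supported measure $\nu$ on $F^*$ of total mass $h$, with
\begin{equation}\label{eq:frost}
\nu(B(x,r))\lesssim r^p\qquad\text{for }r\ge\rho.
\end{equation}
For each atom $x$, choose a chord $L_x\ni x$ that meets $F$ in length at least $\mu$. Let $v_x$ be its unit direction.

Let $P:\R^n\to\R^p$ be a Haar-random rotation followed by the coordinate projection. For every unit vector $u$, we have $\mathbb P(|Pu|\le s)\lesssim s^p$. Put
\[
w_P(x):=\nu\{x':|P(x-x')|\le\rho\}.
\]
By \eqref{eq:frost} and a dyadic decomposition,
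\[
\mathbb E\,w_P(x)\lesssim\int\min\Big\{1,\frac{\rho^p}{|x-x'|^p}\Big\}\,d\nu(x')\lesssim\rho^p\log\frac1\rho.
\]
Hence there are constants $c,C>0$ such that each atom $x$ satisfies
\begin{equation}\label{eq:good}
|Pv_x|\ge c,\qquad w_P(x)\le C\rho^p\log\frac1\rho
\end{equation}
with probability at least $\frac12$. Fix $P$ for which the set $H$ of atoms satisfying \eqref{eq:good} has $\nu(H)\ge h/2$.

Take a maximal $\rho$-separated subset of $P(H)$. By the second inequality in \eqref{eq:good}, it has $\gtrsim h/(\rho^p\log\frac1\rho)$ elements. So the $\rho$-neighborhood $W\subset\R^p$ of $P(H)$ satisfies
\[
|W|\gtrsim h/\log\tfrac1\rho.
\]
Let $F_P\subset\R^p$ be the union of the $K$ balls of radius $2\rho$ about the projected centers of $F$. Every $z\in W$ lies on a translate of some $P(L_x)$, $x\in H$, by a vector of length at most $\rho$. By the first inequality in \eqref{eq:good}, this translate meets $F_P$ in length at least $c\mu$. Lemma \ref{lem:eucl}(i) with $N=p$ now gives $|W|\lesssim_\epsilon\rho^{-\epsilon}\mu^{-p}K\rho^p$. The two bounds on $|W|$ prove the proposition.
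\end{proof}

\subsection{Induction on scales}

Write $a:=A-(n-p)\ge0$. Then \eqref{eq:K} reads
\begin{equation}\label{eq:Ka}
|Y(E,\lambda)|\lessapprox\delta^{-a}\lambda^{-p}K\delta^p.
\end{equation}
Since $Y$ is bounded, and $Y(E,\lambda)$ is empty for $\lambda>|J|$, this holds trivially with $p$ in place of $a$. Let $a_*$ be the infimum of all $a'\ge a$ for which it holds with $a'$ in place of $a$. The infimum is attained because $\lessapprox$ allows a factor $\delta^{-\epsilon}$. We must show that $a_*=a$.

Fix $0<\eta<1$. Let $E$ be a union of $K\ge1$ balls of radius $\delta$, and put $L:=\log\frac1\delta$. We may assume that $\delta$ is small and that $\delta\le\lambda\le|J|$, since \eqref{eq:Ka} is trivial otherwise.

Let $y\in Y(E,\lambda)$, and choose $\gamma\in\Gamma(y)$ with $|\gamma^{-1}(E)|\ge\lambda$. The intervals $I$ in which $\gamma^{-1}(E)$ has density less than $\lambda/(2|J|)$ contribute at most $\lambda/2$. So there is a dyadic number $\mu$, with $\lambda\lesssim\mu\le1$, such that
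\begin{equation}\label{eq:mu}
\#\{I:\ |\gamma^{-1}(E)\cap I|\ge\mu\tau\}\gtrsim\frac{\lambda}{\mu\tau L}.
\end{equation}
There are $O(L)$ values of $\mu$, so it suffices to treat the labels $y$ belonging to one of them. Let $E^*$ be the union of all arcs $\gamma(I)$ of the system with $|\gamma^{-1}(E)\cap I|\ge\mu\tau$.

\begin{claim}\label{claim:cover}
We have $E^*\subset\bigcup_rE_r$, where $r$ runs over dyadic numbers with $\delta\le r\lesssim\tau$, the set $E_r$ is a union of $K_r$ balls of radius $r$, and
\begin{equation}\label{eq:cover}
K_rr^p\lessapprox\mu^{-p}K\delta^p.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:cover}]
Let $\{x_j\}$ be a maximal $\tau$-separated subset of $X$. Let $K^{(j)}$ be the number of balls of $E$ that meet $B(x_j,(C_0+2)\tau)$. Since $\delta\le\tau$, we have $\sum_jK^{(j)}\lesssim K$.

Consider one of the arcs $\gamma(I)$ that make up $E^*$, and suppose that it meets $B(x_j,\tau)$. Let $l$ be the affine map from Definition \ref{def:system}. Then $\Psi_{x_j}\circ\gamma$ and $l$ differ by $O(\delta)$ on $I$. Consequently $l(I)$ lies in a ball of radius $C\tau$ about $\Psi_{x_j}(x_j)$. Moreover, it meets a set $F_j$ in length $\gtrsim\mu\tau$, where $F_j$ is a union of $K^{(j)}$ balls of radius $C\delta$ that does not depend on the arc.

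Dilate by $(C\tau)^{-1}$, apply Proposition \ref{prop:content} with $\rho=\delta/\tau$, and dilate back. All these segments $l(I)$ are covered by balls with radii $\delta\le r_i\lesssim\tau$ and
\[
\sum_ir_i^p\lessapprox\mu^{-p}K^{(j)}\delta^p.
\]
Enlarged by a constant factor, the balls cover the images under $\Psi_{x_j}$ of the arcs themselves. Pull them back by $\Psi_{x_j}$, round the radii up to dyadic numbers, and sum over $j$.
\end{proof}

Each arc counted in \eqref{eq:mu} is contained in $E^*$, and there are $O(L)$ values of $r$. Pigeonholing twice, we find for each $y$ a value of $r$ such that
\begin{equation}\label{eq:r}
\#\Big\{I:\ |\gamma^{-1}(E_r)\cap I|\ge\frac{c\tau}L\Big\}\ge\frac{c\lambda}{\mu\tau L^2}.
\end{equation}
Fix $r$. There are two cases.

Suppose that $r\ge\delta^{1-\eta}$. By \eqref{eq:r}, the labels in question lie in $Y(E_r,c^2\lambda\mu^{-1}L^{-3})$. Apply \eqref{eq:Ka} at scale $r$ with exponent $a_*$, and then \eqref{eq:cover}. These labels have measure
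\[
\lessapprox r^{-a_*}(\lambda/\mu)^{-p}K_rr^p\lessapprox\delta^{-(1-\eta)a_*}\lambda^{-p}K\delta^p.
\]

Suppose that $r<\delta^{1-\eta}$. Cover $E_r$ by a union $E'$ of $K'\lesssim\delta^{-n\eta}K_r$ balls of radius $\delta$. As $c/L\ge L^{-2}$, the intervals in \eqref{eq:r} are full for $(\gamma,E')$. So the labels lie in $Y^\seg_\delta(E',c\lambda\mu^{-1}L^{-2})$. By $\bK^\seg(p,A)$ and \eqref{eq:cover}, they have measure
\[
\lessapprox\delta^{-a}(\lambda/\mu)^{-p}K'\delta^p\lessapprox\delta^{-a-n\eta}\lambda^{-p}K\delta^p.
\]

Summing over $\mu$ and $r$, we conclude that
\[
a_*\le\max\{(1-\eta)a_*,\ a+n\eta\}.
\]
If $a_*>a\ge0$, this is false for small $\eta$. Hence $a_*=a$, and Theorem \ref{thm:red} is proved. \qed

\subsection{Passing to maximal functions}

The following standard facts will be used in both applications.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item[(i)] The set of pairs $(p,A)$ for which $\bK(p,A)$ holds is convex, and it is preserved when $p$ is increased. The same is true of $\bK^\seg$.
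\item[(ii)] Suppose that $\bK(p,A)$ holds with $p\ge1$ and $A\ge0$. Fix $C\ge1$, and put
\[
M_\delta f(y):=\sup_{\gamma\in\Gamma(y)}\int_J\delta^{-n}\int_{B(\gamma(t),C\delta)}|f|\,dx\,dt.
\]
Then $\|M_\delta f\|_{L^p(Y)}\lessapprox\delta^{-A/p}\|f\|_p$, the left side being an upper integral if necessary.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take geometric means in \eqref{eq:K}, and recall that only $\lambda\le|J|$ matters.

For (ii), let $\|f\|_p=1$. On each cube $Q$ of a $\delta$-grid, let $g$ be the average of $|f|$ over a large fixed dilate of $Q$. Then $\|g\|_p\lesssim1$, $g\lesssim\delta^{-n}$, and
\[
M_\delta f(y)\lesssim\sup_{\gamma\in\Gamma(y)}\int_Jg(\gamma(t))\,dt.
\]
The region $g\le1$ contributes $O(1)$. The rest splits into $O(\log\frac1\delta)$ level sets $E_j=\{2^j<g\le2^{j+1}\}$. Each consists of $K_j$ cubes, where $K_j\delta^n\lesssim2^{-jp}$.

Let $h_j(y):=\sup_{\gamma\in\Gamma(y)}|\gamma^{-1}(E_j)|$. Integrate \eqref{eq:K} against $\lambda^{p-1}d\lambda$ over $\delta^n\le\lambda\le|J|$, and use the trivial bound for $\lambda<\delta^n$. We get $\|h_j\|_p^p\lessapprox\delta^{-A}K_j\delta^n$. Hence $2^j\|h_j\|_p\lessapprox\delta^{-A/p}$, and it remains to sum over $j$.
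\end{proof}

\section{Proofs of Theorem \ref{thm:phase} and Corollary \ref{cor:osc}}

\subsection{Proof of Theorem \ref{thm:phase}: Part (a)}

The curves have bounded diameter, and the family is invariant under translations in $x$. Cutting $f$ into pieces supported in unit cubes, we may therefore restrict $\omega$ to a bounded set. We obtain a curve system with $J=[-\epsilon_\phi,\epsilon_\phi]$ and $Y=B(0,\epsilon_\phi)$, in which $\Gamma(y)$ consists of the curves
\[
\gamma(t)=(\omega-\nabla_y\psi(t;y),\,t).
\]
By Taylor's theorem it is $2$-straight, with $\Psi_x$ the identity. Also $\cK_\delta f\lesssim M_\delta f$. We take $\epsilon_\phi$ so small that the maps
\[
y\mapsto(c_1(y),\dots,c_m(y))\qquad\text{and}\qquad y\mapsto\partial_t\nabla_y\psi(t;y),\quad t\in J,
\]
are uniformly bi-Lipschitz on $Y$.

The first claim is Nadjimzadah's lifting argument \cite{Nad26}, which is also used in \cite{HJ26}.

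\begin{claim}\label{claim:lift}
$\bK(D+1,0)$ holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:lift}]
Use coordinates $z=(z_{ij})$ on $\R^D$, with $1\le i\le m$ and $1\le j\le d_i$. Define
\[
\Pi(z,t):=\Big(\Big(\sum_{j=1}^{d_i}t^{j-1}z_{ij}\Big)_{1\le i\le m},\,t\Big).
\]
Let $y\in Y(E,\lambda)$. Write the $i$-th component of a corresponding curve as $\sum_{j=0}^{d_i}b_{ij}t^j$, so that $b_{id_i}=-c_i(y)$. Put $v_{i0}=0$ and $v_{id_i}=b_{id_i}$, and choose $v_{ij}\in[-1,1]$ arbitrarily for $0<j<d_i$. The line
\[
z_{ij}(t)=b_{i,j-1}-v_{i,j-1}+tv_{ij}
\]
is mapped by $\Pi$ onto the curve, because the terms containing the free parameters cancel. The slopes of the lines obtained in this way form a set of measure $\gtrsim|Y(E,\lambda)|$.

For $t\in J$, all these lines stay in a fixed box. At fixed $t$ and fixed $(z_{ij})_{j\ge2}$, the map $\Pi$ is a translation in $(z_{i1})_i$. So the part of $\Pi^{-1}(E)$ in the box is covered by $O(K\delta^{m-D})$ balls of radius $\delta$. Lemma \ref{lem:eucl}(ii) with $N=D+1$ gives
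\[
|Y(E,\lambda)|\lessapprox\lambda^{-D-1}K\delta^{m-D}\delta^{D+1}=\lambda^{-D-1}K\delta^n.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:zoom}
$\bK^\seg(1,\frac m2)$ holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:zoom}]
Here $\tau\simeq\delta^{1/2}$. For an interval $I$ with center $t_I$, let $K_I$ be the number of balls of $E$ that meet $\R^m\times I$. Then $\sum_IK_I\lesssim K$. Let $Y_I$ be the set of $y$ for which $I$ is full for some $\gamma\in\Gamma(y)$.

On $I$, such a curve stays within $O(\delta)$ of its tangent line at $t_I$, whose slope is $-\partial_t\nabla_y\psi(t_I;y)$. Enlarge the $K_I$ balls by a constant factor and dilate by $\tau^{-1}$. Lemma \ref{lem:eucl}(ii), with $N=n$ and $\rho\simeq\delta/\tau$, gives
\[
|Y_I|\lessapprox K_I(\delta/\tau)^n.
\]
Every point of $Y^\seg_\delta(E,\lambda)$ lies in at least $\lambda/\tau$ of the sets $Y_I$. Therefore
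\[
|Y_\delta^\seg(E,\lambda)|\le\frac\tau\lambda\sum_I|Y_I|\lessapprox\lambda^{-1}\tau^{-m}K\delta^n.\qedhere
\]
\end{proof}

Since $Y^\seg_\delta(E,\lambda)\subset Y(E,\lambda(\log\frac1\delta)^{-2})$, Claim \ref{claim:lift} also gives $\bK^\seg(D+1,0)$. By Claim \ref{claim:zoom} and convexity,
\[
\bK^\seg\Big(p,\ \frac{m(D+1-p)}{2D}\Big)\qquad\text{holds for }1\le p\le D+1.
\]
Theorem \ref{thm:red} now yields $\bK(p,p\alpha_D(p))$ for $p=1,\dots,n$. Claim \ref{claim:lift} yields the same for $p\ge D+1$. The function $p\mapsto p\alpha_D(p)$ is piecewise linear, with corners only at $p_D\le n$ and at $D+1$. By Lemma \ref{lem:max}(i), the statement $\bK(p,p\alpha_D(p))$ therefore holds for all $p\ge1$ outside $G(p_D)$. Lemma \ref{lem:max}(ii) completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:phase}: Part (b)}

The examples are truncated variants of those in \cite{BG11,GHI19}.

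\begin{claim}\label{claim:block}
For each $\ell\ge2$ there are a constant $2\times2$ matrix $M\ne0$ and a symmetric polynomial $2\times2$ matrix $A(t)$ such that
\[
A(0)=0,\qquad A'(0)=I,\qquad\det(M+A(t))=ct^\ell\ \text{ with }c\ne0,
\]
and the rows of $A$ have degrees at most $d_1=\lfloor\ell/2\rfloor$ and $d_2=\lceil\ell/2\rceil$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:block}]
For $\ell=2$, take $A=tI$ and $M=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. For $\ell=3$, take $A=\operatorname{diag}(t,t+t^2)$ and $M=\left(\begin{smallmatrix}-1&1\\-1&1\end{smallmatrix}\right)$.

Let $\ell\ge4$. The polynomial $g=1+t^2-2t^{\ell-2}$ has degree $\ell-2$ and the real root $1$. It therefore has real factors of every degree up to $\ell-2$. Write $g=g_1g_2$ with $\deg g_i=d_i-1$ and $g_i(0)=1$, and put
\[
A=\begin{pmatrix}tg_1&t^2\\t^2&tg_2\end{pmatrix},\qquad M=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
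\]
Then $\det(M+A)=t^2g-t^2(1+t^2)=-2t^\ell$.
\end{proof}

Let $\mathbf A$ and $\mathbf M$ be block diagonal, with $m/2$ copies of $A$ and $M$, and take $\psi=\frac12\langle\mathbf A(t)y,y\rangle$. This phase is positive definite. The matrix formed by the coefficients of $t^{d_i}$ in the rows of $A$ has determinant $c\neq 0$. So the phase has degree $\ell m/2=D$.

Put $\lambda=\delta^{1/\ell}$. For $|t|\le\lambda$, one singular value of $M+A(t)$ is $\simeq1$ and the other is $O(\delta)$. Choose $\omega=-\mathbf My$. The corresponding curves are $x=-(\mathbf M+\mathbf A(t))y$. At each time $|t|\le\lambda$, their $\delta$-neighborhoods lie in a set of measure $O(\delta^{m/2})$. So there is a set $E$ with $|E|\lesssim\lambda\delta^{m/2}$ and $\cK_\delta\mathbf 1_E\gtrsim\lambda$ on all of $Y$. Hence
\[
\|\cK_\delta\|_p^p\gtrsim\lambda^{p-1}\delta^{-m/2}=\delta^{-\frac{m(D+1-p)}{2D}}.
\]
The other two terms in $\alpha_D$ come from a $\delta$-ball and a unit ball. \qed

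\subsection{Proof of Corollary \ref{cor:osc}}

Since $m$ is even, we have $\frac m2\le k\le m$. Put $p=k+1$, so that $s=p'$ and $\frac np-1=\frac{m-k}{k+1}$. By Theorem \ref{thm:BHR}, it suffices to verify \eqref{eq:BHR}. After a linear rescaling of $x$, $t$ and $y$, we may assume that Theorem \ref{thm:phase}(a) holds with $\epsilon_\phi=10$.

If $N\ge R^2$, the tubes lie in straight tubes of comparable size whose slopes are bi-Lipschitz in $y$. Then \eqref{eq:BHR} is the dual form of the Euclidean bound \eqref{eq:conj} at scale $R^{-1/2}$.

Let $N\le R^2$. Dilate by $N^{-1}$, so that the tubes have radius $\delta=R^{1/2}/N$ and length $\simeq\tau:=R/N$. If $y_T$ is the direction of $T$ and $|y-y_T|\le\delta/\tau$, then $T$ lies in a $C\delta$-tube of direction $y$. The balls $B(y_T,\delta/\tau)$ have bounded overlap; call their union $W$. For $g\ge0$, Theorem \ref{thm:phase}(a) gives
\begin{align*}
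\int g\sum_T\mathbf 1_T\lesssim\tau^m\int_W\cK_{C\delta}g
&\lessapprox\tau^m\big(\#\mathbb T\,(\delta/\tau)^m\big)^{1/s}\delta^{1-\frac np}\|g\|_p\\
&\simeq(\tau/\delta)^{\frac np-1}\Big(\sum_T|T|\Big)^{1/s}\|g\|_p.
\end{align*}
Since $\tau/\delta=R^{1/2}$ and $\delta\ge R^{-3/2}$, this is \eqref{eq:BHR}. \qed

\section{Proofs of Theorem \ref{thm:mfd} and Corollary \ref{cor:gap}}

\subsection{Proof of Theorem \ref{thm:mfd}: Part (a)}

Work in a coordinate chart containing a neighborhood of $U$. Let $Y=U$ and $J=[-\epsilon_\cM,\epsilon_\cM]$, and let $\Gamma(y)$ consist of the unit speed geodesics with $\gamma(0)=y$. Then $\cN_\delta f\lesssim M_\delta f$.

This system is $3$-straight. Indeed, let $\Psi_x$ be normal coordinates centered at $x$. Their Christoffel symbols are $O(\tau)$ within distance $O(\tau)$ of $x$. So $(\Psi_x\circ\gamma)''=O(\tau)$ on the arcs in Definition \ref{def:system}, and these arcs stay within $O(\tau^3)$ of their tangent lines.

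\begin{claim}\label{claim:hopf}
On an $r$-quotient, $\bK(n+r,0)$ holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:hopf}]
Let $\Pi$ be the submersion. The total space has constant curvature, so it has a local chart in $\R^{n+r}$ in which geodesics are straight lines. In the non-flat case, this chart is the central projection of a quadric. Horizontal lifts of geodesics of $\cM$ are geodesics \cite[Chapter 7]{ON83}. Thus, for each point $z$ over $y$, every $\gamma\in\Gamma(y)$ lifts to a line segment through $z$.

Fix a small open set $V\simeq U\times B^r$ over $U$, using coordinates in which $\Pi$ is a projection. If $\epsilon_\cM$ is small, the lifts through points of $V$ stay in a fixed compact subset $V'$ of the chart, and their speed is $\simeq1$. The set $\Pi^{-1}(E)\cap V'$ is covered by $O(K\delta^{-r})$ balls of radius $\delta$. The set $\Pi^{-1}(Y(E,\lambda))\cap V$ has measure $\gtrsim|Y(E,\lambda)|$. Lemma \ref{lem:eucl}(i) with $N=n+r$ gives
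\[
|Y(E,\lambda)|\lessapprox\lambda^{-n-r}K\delta^{-r}\delta^{n+r}.\qedhere
\]
\end{proof}

If $0<\lambda<\tau$, then $Y^\seg_\delta(E,\lambda)=Y^\seg_\delta(E,\tau)$. So in proving $\bK^\seg$ we may assume that $\lambda\ge\tau\simeq\delta^{1/3}$. For $p\le n+r$, Claim \ref{claim:hopf} then gives
\[
|Y_\delta^\seg(E,\lambda)|\lessapprox\lambda^{-n-r}K\delta^n\lesssim\delta^{-\frac{n+r-p}3}\lambda^{-p}K\delta^n.
\]
By Theorem \ref{thm:red}, $\bK(p,p\beta_r(p))$ holds for $p=1,\dots,n$. By Claim \ref{claim:hopf}, it holds for $p\ge n+r$. The corners of $p\mapsto p\beta_r(p)$ are at $n-\frac r2$ and $n+r$. Lemma \ref{lem:max} completes the proof. \qed

\subsection{Preliminaries in Riemannian geometry}

The lower bounds $\delta^{1-n/p}$ and $1$ again come from balls. The remaining one comes from the next lemma, which extends the Fermi coordinate construction of \cite{MS97,Sog99}.

\begin{lemma}\label{lem:example}
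Let $\sigma$ be an $r$-dimensional submanifold through $x_1\in U$. Let $\cV\subset T\cM|_\sigma$ be a subbundle of rank $r$ that is orthogonal to $\sigma$ and is preserved by parallel transport in $\cM$ along $\sigma$. Suppose that for some unit vector $v\perp T_{x_1}\sigma\oplus\cV_{x_1}$ the map
\begin{equation}\label{eq:twist}
T_{x_1}\sigma\to\cV_{x_1},\qquad\xi\mapsto\operatorname{proj}_\cV R(\xi,v)v
\end{equation}
is invertible. Then $\|\cN_\delta\|_p^p\gtrsim\delta^{-(n+r-p)/3}$.
\end{lemma}

\begin{proof}
Shrink $\sigma$ to a small neighborhood of $x_1$. Let $\mathcal W:=(T\sigma\oplus\cV)^\perp$, and let $\Sigma$ be the image under the exponential map of a neighborhood of the zero section of $\mathcal W$. This is a submanifold of codimension $r$, and $T\Sigma=\cV^\perp$ along $\sigma$.

The second fundamental form $\mathrm{II}$ of $\Sigma$ vanishes at every point of $\sigma$. Indeed, $\mathrm{II}(\xi,\cdot)=0$ for $\xi\in T\sigma$, because $\cV^\perp$ is parallel along $\sigma$. Also $\mathrm{II}(w,w)=0$ for $w\in\mathcal W$, because the geodesic $\exp(tw)$ lies in $\Sigma$. Polarization gives the assertion.

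Write $\Sigma=\{h=0\}$, where $h$ is a submersion to $\R^r$. Let $q\in\sigma$, and let $u\in\cV_q^\perp$ be a unit vector. The function $t\mapsto h(\exp_q(tu))$ and its first two derivatives vanish at $t=0$, so it is $O(|t|^3)$. Put $\lambda=\delta^{1/3}$. For $|t|\le\lambda$, the $\delta$-ball about $\exp_q(tu)$ lies in
\[
E:=\{x:\ \operatorname{dist}(x,\sigma)\le2\lambda,\ |h(x)|\le C\delta\},
\]
and
\[
|E|\lesssim\lambda^{n-2r}\delta^r=\lambda^{n+r}.
\]

Next we show that these geodesics sweep out an open set. The map $F(q,u)=\exp_q(u)$ is defined on the $n$-dimensional total space of $\cV^\perp$. The range of $dF$ at $(x_1,tv)$ contains the values at time $t$ of two kinds of Jacobi fields along $\exp_{x_1}(tv)$. Write $R_0=R(\cdot,v)v$, and use a parallel frame. Varying $u$ in a direction $w\in\cV_{x_1}^\perp$ gives
\[
J^w(t)=tw-\tfrac16t^3R_0w+O(t^4).
\]
Moving $q$ in a direction $\xi\in T_{x_1}\sigma$, while transporting $u$ in parallel, gives
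\[
J_\xi(t)=\xi-\tfrac12t^2R_0\xi+O(t^3).
\]
Since $\xi\in\cV_{x_1}^\perp$, the range of $dF$ contains
\[
t^{-1}J^w(t)=w+O(t^2)\qquad\text{and}\qquad-3t^{-2}\big(J_\xi(t)-t^{-1}J^\xi(t)\big)=R_0\xi+O(t).
\]
By \eqref{eq:twist}, these vectors span $\R^n$ when $t>0$ is small. Fix such a $t$, small compared with $\epsilon_\cM$ and with the distance from $x_1$ to $\partial U$. Then $F$ maps a neighborhood of $(x_1,tv)$ onto an open subset of $U$ that does not depend on $\delta$. On this set, $\cN_\delta\mathbf 1_E\gtrsim\lambda$. Therefore $\|\cN_\delta\|_p^p\gtrsim\lambda^{p-n-r}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mfd}: Part (b)}

By Schur's lemma, there is a point $x_1\in U$ at which the sectional curvature depends on the plane. We claim that for some unit vector $v$ at $x_1$, the symmetric map $R(\cdot,v)v$ is not scalar on $v^\perp$. Otherwise it would equal $c(v)I$ for every $v$, with $c(v)=c(w)$ whenever $v\perp w$. Since $n\ge3$, any two vectors have a common perpendicular, so $c$ would be constant.

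For this $v$ there are orthonormal vectors $\xi,\zeta\perp v$ with $\langle R(\xi,v)v,\zeta\rangle\ne0$. Apply Lemma \ref{lem:example} with $r=1$. Take $\sigma$ to be the geodesic tangent to $\xi$, and let $\cV$ be spanned by the parallel transport of $\zeta$. \qed

\subsection{Proof of Theorem \ref{thm:mfd}: Part (c)}

First let $\cM=(Z\times\R)^r\times\R^{n-3r}$. At every point of $Z\times\R$, the sectional curvature depends on the plane. In the $i$-th factor, choose $\sigma_i,\xi_i,\zeta_i,v_i$ as in Part (b). Let $\sigma$ be the product of the $\sigma_i$, let $\cV$ be spanned by the $\zeta_i$, and put $v=r^{-1/2}\sum_iv_i$. The map \eqref{eq:twist} is diagonal with non-zero entries, so Lemma \ref{lem:example} applies.

Now let $\cM$ be a quaternionic projective or hyperbolic space, with local quaternionic structure $J_1,J_2,J_3$. Up to a non-zero constant factor,
\begin{align*}
R(\xi,\xi')w={}&\langle\xi',w\rangle\xi-\langle\xi,w\rangle\xi'\\
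&+\sum_{a=1}^3\big(\langle J_a\xi',w\rangle J_a\xi-\langle J_a\xi,w\rangle J_a\xi'-2\langle J_a\xi,\xi'\rangle J_aw\big).
\end{align*}
Since $n\ge16$, we can choose unit vectors $e_1,e_2,e_3,e_4$ at $x_1$ that span mutually orthogonal quaternionic lines. Let $\sigma$ be the totally real, totally geodesic submanifold tangent to $e_1,e_2,e_3$. Let $\cM'\supset\sigma$ be the totally geodesic submanifold tangent to their quaternionic span.

The normal bundle of $\cM'$ is parallel along $\sigma$. By the curvature formula, $R(\xi,\xi')$ annihilates it whenever $\xi,\xi'\in T\sigma$, so it is flat along $\sigma$. Hence $\operatorname{span}(J_1e_4,J_2e_4,J_3e_4)$ extends near $x_1$ to a parallel subbundle $\cV$ along $\sigma$. Put
\[
v=\tfrac12(J_1e_1+J_2e_2+J_3e_3+e_4).
\]
This unit vector is orthogonal to $T_{x_1}\sigma$ and to $\cV_{x_1}$. We have $\langle e_b,J_av\rangle=-\frac12\delta_{ab}$, and therefore
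\[
R(e_b,v)v=e_b+3\sum_a\langle e_b,J_av\rangle J_av=e_b-\tfrac32J_bv.
\]
The projection of this vector to $\cV$ is $-\frac34J_be_4$. So \eqref{eq:twist} is invertible, and Lemma \ref{lem:example} applies with $r=3$. \qed

\medskip
Finally, Corollary \ref{cor:gap} is the case $p=n$ of Part (a), with $r=0$ and $r=1$, together with Part (b).

\end{document}
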